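\documentclass[11pt, reqno]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[mathscr]{eucal}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{leftmargin=*, itemsep={2pt}}

\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\Knum}{\mathrm{K}_{\mathrm{num}}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\NS}{\mathrm{NS}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
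\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fun}{Fun}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}

\begin{document}

\title{Stability conditions on noncommutative abelian varieties and their quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a connected geometric Calabi--Yau category of dimension $n$ has first Hochschild cohomology of dimension at most $2n$, and that it admits a stability condition whenever equality holds. The same is then true of its quotient by any finite group. More generally, we construct stability conditions on every tensor factor of the twisted derived category of an abelian variety. As an ingredient, we show that external products of semistable objects are semistable for Li's stability conditions on smooth projective varieties.
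\end{abstract}

\maketitle

\section{Introduction}

A stability condition in the sense of Bridgeland \cite{bridgeland} serves as a polarization of a triangulated category. The basic problem of the theory is to decide which categories can be polarized. Calabi--Yau categories are of particular interest, both in physics and as a source of moduli spaces.

For derived categories of projective varieties the problem is now solved. Perry and Shah \cite{perry-shah} treated certain strict Calabi--Yau varieties of every dimension, by identifying their derived categories with finite quotients of those of products of elliptic curves and applying a theorem of Liu \cite{liu}. Li \cite{li} then treated all smooth projective varieties. Much less is known for semiorthogonal components $\cC \subset \Db(X)$, which we call \emph{geometric} categories. Some of them have no stability conditions at all \cite{phantoms}, and the question of when to expect one is raised in \cite[\S1]{families}. The known constructions, such as the one for Kuznetsov components of hypersurfaces \cite{ALT}, start from an explicit presentation of $\cC$ or from a degeneration of $\cC$ to a category that is already understood.

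In this paper we give an existence theorem, valid in all dimensions, for geometric categories subject only to conditions on the Serre functor and on Hochschild cohomology. Recall that $\cC$ is \emph{Calabi--Yau of dimension $n$} if its Serre functor is $[n]$, and \emph{connected} if $\HH^{<0}(\cC) = 0$ and $\HH^0(\cC) = \bC$. We call a stability condition \emph{good} if it is numerical and has a mass-Hom bound (Definition~\ref{definition-good}). A good stability condition has the support property for the whole numerical Grothendieck group.

\begin{theorem}
\label{theorem-main}
Let $\cC$ be a connected geometric Calabi--Yau category of dimension $n$.
\begin{enumerate}
\item \label{main-inequality} We have $\dim \HH^1(\cC) \leq 2n$.
\item \label{main-stability} If $\dim \HH^1(\cC) = 2n$, then $\cC$ admits a good stability condition. It can be chosen to be invariant under any given action of a finite group on $\cC$.
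\end{enumerate}
\end{theorem}

If $X$ is a variety with trivial canonical bundle, then equality holds for $\Db(X)$ exactly when $X$ is an abelian variety. We therefore call a category as in~\eqref{main-stability} a \emph{noncommutative abelian variety}. We do not assume that it contains a point-like object, or that it is a deformation of a commutative one.

\begin{corollary}
\label{corollary-quotients}
Let a finite group $\Gamma$ act on a noncommutative abelian variety $\cC$. Then the invariant category $\cC^{\Gamma}$ admits a good stability condition. The semistable objects of fixed class and phase form an algebraic stack of finite type with a proper good moduli space.
\end{corollary}

To prove Theorem~\ref{theorem-main}, we show that $\cC \otimes \cC^{\mathrm{op}}$ is the twisted derived category of the abelian variety $\Aut^0(\cC)$. The difficulty is to pass from this tensor product back to $\cC$, which is done by the following result.

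\begin{theorem}
\label{theorem-factors}
Let $A$ be an abelian variety with a Brauer class $\alpha$, and let $\cC$ and $\cD$ be smooth proper categories such that
\begin{equation*}
\cC \otimes \cD \simeq \Db(A, \alpha).
\end{equation*}
Then $\cC$ admits a good stability condition, which can be chosen to be invariant under any given action of a finite group on $\cC$.
\end{theorem}

The idea comes from linear algebra. A tensor $t \in V \otimes W$ is decomposable if and only if $t \otimes t$ is fixed by exchanging the two copies of $V$. In the same way, exchanging the two copies of $\cC$ defines an autoequivalence $\tau$ of the twisted derived category of $A \times A$. We find a stability condition on $(A,\alpha)$ whose square is fixed by $\tau$, and deduce that for a suitable $F \in \cD$ the Harder--Narasimhan filtration of any $E \boxtimes F$ comes from a filtration of $E$.

For this argument we must control Harder--Narasimhan filtrations of external products. The statement we need holds on arbitrary varieties. For a smooth subvariety $X$ of a projective space, or of a product of two projective spaces, let $\sigma_a^X$ be the stability condition of volume $a \gg 0$ constructed in \cite{li, families, cheng}; we recall it in \S\ref{section-proof-products}. We normalize phases so that skyscraper sheaves have phase $0$.

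\begin{theorem}
\label{theorem-products}
Let $X \subset \bP^r$ and $Y \subset \bP^s$ be smooth projective varieties, and let $a \gg 0$ be rational. If $E$ is $\sigma_a^X$-semistable of phase $\phi$ and $F$ is $\sigma_a^Y$-semistable of phase $\psi$, then $E \boxtimes F$ is $\sigma_a^{X \times Y}$-semistable of phase $\phi + \psi$.
\end{theorem}

The proof is by potential theory. On powers of $\bP^1$, the amount by which the theorem could fail is a bounded subharmonic function of the complexified volume. It tends to zero at almost every point of the real axis, so it vanishes.

\begin{example}[Noncommutative abelian surfaces]
Theorem~\ref{theorem-main} applies to every geometric Calabi--Yau category of dimension $2$ with the Hochschild cohomology of an abelian surface. Categories of this kind are the counterparts of K3 categories for hyperk\"ahler varieties of Kummer type, and have been studied from this point of view by Bayer, Perry, Pertusi, and Zhao \cite{BPPZ}.
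\end{example}

\begin{example}[Quotients of products]
A tensor product $\cC_1 \otimes \cdots \otimes \cC_k$ of noncommutative abelian varieties is again one. If each factor has a $\bZ/2$-action, Corollary~\ref{corollary-quotients} applies to the kernel of the sum map $(\bZ/2)^k \to \bZ/2$. For elliptic curves, the resulting quotients are the derived categories of Cynk--Hulek varieties \cite{perry-shah}. The corollary also applies to all symmetric powers $(\cC^{\otimes k})^{\mathfrak{S}_k}$, and to finite groups acting on an ordinary abelian variety by Fourier--Mukai transforms.
\end{example}

\begin{remark}
We do not settle the existence problem for all geometric Calabi--Yau categories. Our method uses the large group $\Aut^0(\cC)$, and says nothing about a category with $\HH^1 = 0$ unless it is a quotient as in Corollary~\ref{corollary-quotients}.
\end{remark}

\subsection*{Related work}
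The expectation that stability conditions can be multiplied appears in \cite{HKK}. Products with a curve were constructed in \cite{liu}, and external products of stable objects are studied in low dimensions in \cite{fan}. The use of plurisubharmonic functions on stability manifolds goes back to ideas of Kontsevich on categorical K\"ahler geometry, cf.\ \cite{HKKP}.

The results of \S\ref{section-abelian} are auxiliary. The stability conditions constructed there were predicted in \cite{BMT, polishchuk-phases}, and our uniqueness statement is an analog of the theorem of \cite{LMPSZ} for products of curves. Rescaling by isogenies and restricting to hyperplane sections are techniques from \cite{BMS, li}. The spinor description of the cohomology of an abelian variety is taken from \cite{GLO}. Stability conditions on twisted varieties are constructed in \cite{twisted}.

\subsection*{Organization of the paper}
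In \S\ref{section-products} we prove Theorem~\ref{theorem-products}. In \S\ref{section-abelian} we construct and characterize a family of stability conditions on an abelian variety. In \S\ref{section-factors} we prove Theorem~\ref{theorem-factors}, and in \S\ref{section-nc} we deduce Theorem~\ref{theorem-main} and Corollary~\ref{corollary-quotients}.

\subsection*{Conventions}
We work over $\bC$. A category means a small idempotent-complete $\bC$-linear stable $\infty$-category, and functors are $\bC$-linear and derived. In the definition of a geometric category, the ambient variety is smooth and projective. For a stability condition $\sigma = (Z, \cP)$ and an object $E \neq 0$, we write $\phi^+(E)$ and $\phi^-(E)$ for the phases of the first and last Harder--Narasimhan (HN) factors of $E$.

\section{External products}
\label{section-products}

This section is devoted to Theorem~\ref{theorem-products}. We first collect the general facts about stability conditions that are used throughout the paper.

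\subsection{Good stability conditions}
\label{section-good}
Let $\cC$ be a smooth proper category. Fix a classical generator $G$, and set $h(E) = \sum_i \dim \Hom(G, E[i])$. Another choice of $G$ changes $h$ by at most a constant factor. A functor $\Phi$ between smooth proper categories has adjoints, so $h(\Phi E) \leq C h(E)$ for a constant $C$ depending on $\Phi$.

The mass $m(E) = m_\sigma(E)$ is the sum of $|Z|$ over the HN factors of $E$. It is subadditive in exact triangles \cite[Proposition 3.3]{ikeda}. By smoothness, the identity functor is a summand of a finite iterated extension of shifts of $\RHom(G,-) \otimes G$. Hence there is a constant $C$ such that
\begin{equation}
\label{equation-complexity}
\text{each $E$ is a summand of an iterated extension of at most $C h(E)$ shifts of $G$.}
\end{equation}
In particular, $m$ is bounded by a multiple of $h$.

\begin{definition}
\label{definition-good}
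A stability condition on $\cC$ is \emph{good} if $Z$ factors through $\Knum(\cC)$ and there is a constant $C$ such that $h(E) \leq C m(E)$ for all $E$.
\end{definition}

This inequality is the mass-Hom bound of Halpern-Leistner and Robotis \cite{HLR}. Euler characteristics are bounded by multiples of $h$, so it implies the support property for $\Knum(\cC)$, as observed in \cite[Theorem 2.1]{cheng}. We use the following results.
\begin{enumerate}[label=(\alph*)]
\item \label{fact-deformation} \cite[Theorem 7.1]{bridgeland} Let $\sigma$ be good and $0 < \epsilon < 1/8$. If $W \colon \Knum(\cC) \to \bC$ satisfies $|W - Z| < \sin(\pi \epsilon)|Z|$ on semistable objects, then $W$ is the central charge of a stability condition whose slicing has distance less than $\epsilon$ from $\cP$. The two masses are comparable, so the new stability condition is good.
\item \label{fact-pullback} \cite[Corollary 2.2.2]{polishchuk} Let $f \colon Y \to X$ be a finite morphism of smooth projective varieties, and let $\sigma$ be a good stability condition on $X$ with $f_*\cO_Y \otimes \cP(\phi) \subset \cP(\geq \phi)$ for all $\phi$. Then there is a stability condition $f^\sharp \sigma$ on $Y$ with central charge $Z \circ f_*$ and slicing $(f_*)^{-1}\cP$.
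\item \label{fact-descent} \cite{polishchuk, MMS}, \cite[Theorem 4.8]{PPZ} Let a finite group $\Gamma$ act on $\cC$. A $\Gamma$-invariant stability condition on $\cC$ induces one on $\cC^\Gamma$, whose semistable objects, phases, and central charges are computed in $\cC$. The stability conditions so obtained are those whose slicing is preserved by tensoring with the regular representation.
\item \label{fact-connected} \cite[Theorem 3.5.1]{polishchuk}, \cite[Theorem 1.1]{FLZ} A numerical stability condition on an abelian variety $A$ is invariant under translations and under $\Pic^0(A)$, and all skyscraper sheaves are stable of the same phase.
\end{enumerate}
The operations in~\ref{fact-pullback} and~\ref{fact-descent}, and the inverse of the latter, preserve goodness by adjunction.

\subsection{A maximum principle}
Let $\cC_1$ and $\cC_2$ be nonzero smooth proper categories. Suppose we are given holomorphic families of good stability conditions on $\cC_1$, $\cC_2$, and $\cC_1 \otimes \cC_2$, parameterized by $z$ in a domain in $\bC$. Set
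\begin{align*}
\delta^+(z) & = \sup \{ \phi(K) - \phi(E) - \phi(F) \mid \Hom(K, E \boxtimes F) \neq 0 \}, \\
\delta^-(z) & = \sup \{ \phi(E) + \phi(F) - \phi(K) \mid \Hom(E \boxtimes F, K) \neq 0 \},
\end{align*}
where $E$, $F$, and $K$ run over objects that are semistable at $z$. The inclusions
\begin{equation}
\label{equation-multiplicative}
\cP(\phi) \boxtimes \cP(\psi) \subset \cP(\phi + \psi) \quad \text{for all } \phi, \psi \in \bR
\end{equation}
hold at $z$ if and only if $\delta^+(z) \leq 0$ and $\delta^-(z) \leq 0$.

\begin{lemma}
\label{lemma-subharmonic}
If the functions $\delta^{\pm}$ are finite, then they are continuous and subharmonic.
\end{lemma}

\begin{proof}
We treat $\delta^+$; the other case is identical. The supremum need not be attained, so we penalize large objects. For $0 \leq \epsilon \leq 1$, let $\delta_\epsilon(z)$ be the supremum of
\begin{equation}
\label{equation-penalized}
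\phi(K) - \phi(E) - \phi(F) - \epsilon \log |Z(K) Z(E) Z(F)|
\end{equation}
over the same triples. Locally in $z$, the support property bounds the masses of nonzero objects from below by a positive constant. Thus $\delta_\epsilon \leq \delta^+ + O(\epsilon)$ locally uniformly, and $\delta_\epsilon \to \delta^+$ pointwise as $\epsilon \to 0$.

Each $\delta_\epsilon$ is continuous. Indeed, let $(K,E,F)$ be a triple at a point $z'$ near $z$. The HN factors of these objects at $z$ have nearly the same phases as the objects themselves, and their masses are larger by at most a factor near $1$, uniformly in the triple. Some triple of factors satisfies $\Hom(K_i, E_j \boxtimes F_k) \neq 0$. Hence $\delta_\epsilon(z) \geq \delta_\epsilon(z') - o(1)$, and the same holds with $z$ and $z'$ exchanged.

Now fix $\epsilon > 0$ and $z$. The triples for which~\eqref{equation-penalized} is at least $\delta_\epsilon(z) - 1$ have bounded masses, so they lie in finitely many numerical classes. The classes determine~\eqref{equation-penalized} modulo $2\bZ$, so the supremum is attained. A maximizing triple consists of stable objects, because otherwise passing to suitable Jordan--H\"older factors would increase~\eqref{equation-penalized}. These objects remain stable near $z$. There~\eqref{equation-penalized} is a harmonic function, which is at most $\delta_\epsilon$ and equals it at $z$. So $\delta_\epsilon$ satisfies the sub-mean value inequality on small circles around every point, and is subharmonic. Letting $\epsilon \to 0$ in the sub-mean value inequality on a fixed circle proves the lemma.
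\end{proof}

We apply this to powers of the projective line. Let $H$ be the class of $\cO(1, \dots, 1)$ on $(\bP^1)^n$. Let $\cA_n$ be the extension closure of the objects $S_1 \boxtimes \cdots \boxtimes S_n$ with $S_j \in \{ \cO[1], \cO(1) \}$; it is a finite length heart. Write $\bH$ for the upper half plane.

\begin{theorem}[{\cite{liu, LMPSZ, li}, \cite[\S\S4--5]{families}}]
\label{theorem-P1}
There is a continuous family $\sigma_z$, $z \in \bH$, of good stability conditions on $(\bP^1)^n$ with central charges $Z_z = \int e^{-zH} \ch(-)$, such that:
\begin{enumerate}
\item Skyscraper sheaves are stable of phase $0$.
\item We have $\sigma_{z+1} = \sigma_z \otimes \cO(H)$.
\item \label{P1-algebraic} If $\Re z$ is close to $1/2$ and $\Im z$ is sufficiently small, then $\cA_n$ is the heart of a rotation of $\sigma_z$.
\end{enumerate}
\end{theorem}

\begin{proposition}
\label{proposition-P1}
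For every $z \in \bH$, the stability conditions $\sigma_z$ on $(\bP^1)^r$, $(\bP^1)^s$, and $(\bP^1)^{r+s}$ satisfy~\eqref{equation-multiplicative}.
\end{proposition}

\begin{proof}
Let $E \in \cP((-1,0])$ on $(\bP^1)^n$. By Serre duality, $\Hom(E, \cO_x[j]) = 0$ for all $x$ unless $0 \leq j \leq n$. So the cohomology sheaves of $E$ lie in degrees $[-n,0]$. It follows that $\delta^{\pm} \leq r+s+2$ on $\bH$.

The simple objects of $\cA_n$ have central charges $z^{j}(1-z)^{n-j}$. These lie in the right half plane on the connected region
\begin{equation*}
\Omega = \{ z \in \bH \mid |\arg z| + |\arg(1-z)| < \pi/2n \}.
\end{equation*}
So over $\Omega$ there is a continuous family of stability conditions with central charges $Z_z$ and with $\cP((-1/2,1/2]) = \cA_n$. Skyscraper sheaves lie in $\cA_n$, so by Theorem~\ref{theorem-P1}\eqref{P1-algebraic} this family agrees with $\sigma_z$ at one point, and hence on all of $\Omega$.

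As $z$ tends to a point of the interval $(0,1)$, the phases of all objects of $\cA_n$ therefore tend to $0$ uniformly. Every semistable object is a shift of an object of $\cA_n$, and $\cA_r \boxtimes \cA_s \subset \cA_{r+s}$. Hence $\limsup \delta^{\pm} \leq 0$ at every point of $(0,1)$, and by periodicity at every point of $\bR \setminus \bZ$. A subharmonic function on $\bH$ which is bounded above, and has nonpositive upper limits at all but countably many boundary points, is nonpositive \cite[Theorem 3.6.9]{ransford}. We conclude by Lemma~\ref{lemma-subharmonic}.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem-products}}
\label{section-proof-products}
Let $P = \bP^r \times \bP^s$, where $s = 0$ is allowed, and let $\xi$ and $\eta$ be the hyperplane classes. Let $g \colon (\bP^1)^{r+s} \to P$ be the quotient by $\mathfrak{S}_r \times \mathfrak{S}_s$.

\begin{theorem}[{\cite{li}, \cite[\S\S5--7]{families}, \cite[Proposition 4.3]{cheng}}]
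\label{theorem-projective}
For rational $a \geq 1$ there is a good stability condition $\sigma_a^P$ on $P$ with central charge $Z_a^P = \int e^{-ia(\xi + \eta)} \ch(-)$, for which $E$ is semistable of phase $\phi$ if and only if $g^*E$ is $\sigma_{ia}$-semistable of phase $\phi$. Moreover:
\begin{enumerate}
\item \label{projective-support} There is a constant $C$ independent of $a$ such that every semistable $E$ satisfies
\begin{equation*}
a^{p+q} \left| \textstyle\int \xi^p \eta^q \, \ch(E) \right| \leq C |Z_a^P(E)| \quad \text{for all } p, q \geq 0.
\end{equation*}
\item \label{projective-twist} For a fixed line bundle $L$, the distance between the slicings of $\sigma_a^P$ and $\sigma_a^P \otimes L$ tends to $0$ as $a \to \infty$.
\end{enumerate}
\end{theorem}

Let $\iota \colon X \times Y \to P$ be the embedding. The sheaf $\iota_*\cO_{X \times Y}$ has a finite resolution by sums of line bundles whose term in degree $0$ is $\cO_P$. By~\eqref{projective-twist}, fact~\ref{fact-pullback} applies for $a \gg 0$, and by definition $\sigma_a^{X \times Y} = \iota^\sharp \sigma_a^P$. The stability conditions $\sigma_a^X$ and $\sigma_a^Y$ are defined in the same way. In all three cases, semistability and phases are detected by the functor $g^* \iota_*$. This functor commutes with external products, so the theorem follows from Proposition~\ref{proposition-P1}. \qed

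\section{Abelian varieties}
\label{section-abelian}

Let $A$ be an abelian variety of dimension $n$. In this section we show that a good stability condition on $A$ is determined by its central charge, and construct one for every complexified ample class.

For an isogeny $f$, the sheaf $f_*\cO$ is a sum of line bundles in $\Pic^0$. By facts~\ref{fact-pullback}--\ref{fact-connected}, the operation $f^\sharp$ is therefore a bijection between the good stability conditions on the target and those on the source. We write $[k]$ for multiplication by $k$ on $A$.

\subsection{Twisting by an ample line bundle}
For a stability condition on a smooth projective variety and a line bundle $L$, we consider the property
\begin{equation}
\label{equation-twist}
\phi^+(E \otimes L^{-1}) \leq \phi^+(E) \quad \text{and} \quad \phi^-(E \otimes L^{-1}) \geq \phi^-(E) - \tfrac{1}{2} \quad \text{for all } E \neq 0.
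\end{equation}
This is a form of the Bayer and restriction properties of \cite{li}. We need it for stability conditions about which nothing is known except that they are good.

\begin{lemma}
\label{lemma-twist}
Let $\sigma$ be a good stability condition on $A$, and let $L$ be very ample. Then $[k]^\sharp \sigma$ satisfies~\eqref{equation-twist} for $k \gg 0$.
\end{lemma}

\begin{proof}
Phases and unlabeled masses refer to $[k]^\sharp\sigma$. By \cite{mukai}, $L^{-1}$ is the Fourier--Mukai transform of a vector bundle $W$ on $\hat{A}$. Hence
\begin{equation*}
\RHom(F, E \otimes L^{-1}) \simeq \mathrm{R}\Gamma(\hat{A}, W \otimes R),
\end{equation*}
where $R$ is a perfect complex whose fiber at $M \in \hat{A}$ is $\RHom(F, E \otimes M)$. If $\phi^-(F) > \phi^+(E)$, then these fibers lie in positive degrees by fact~\ref{fact-connected}. Then so does $R$, and $\Hom(F, E \otimes L^{-1}) = 0$. This proves the first inequality.

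For the second, note that~\eqref{equation-complexity} and goodness give a constant $C$ with
\begin{equation*}
m_\sigma(E \otimes T) \leq C \, h(T) \, m_\sigma(E) \quad \text{for all } E, T \in \Db(A).
\end{equation*}
Fix $D \in |L|$, and write $D_x$ for its translate by $x$. Computing $h$ with a sum of anti-ample line bundles, we find $h([k]_*\cO_D) = O(k^{2n-2})$, because $D$ has dimension $n-1$. By the projection formula,
\begin{equation*}
\sum_{x \in A[k]} m(E \otimes \cO_{D_x}) = m_\sigma([k]_*E \otimes [k]_*\cO_D) \leq C' k^{2n-2} m(E),
\end{equation*}
with $C'$ independent of $k$ and $E$. The sum has $k^{2n}$ terms, and the same estimate holds for $\cO_D(D)$. So for $k \gg 0$, every $E$ fits into exact triangles
\begin{equation*}
E(-D_x) \to E \to T \quad \text{and} \quad E \to E(D_y) \to T'
\end{equation*}
with $m(T), m(T') \leq m(E)/2$, where $x$ and $y$ depend on $E$. By fact~\ref{fact-connected}, twisting by any $\cO(D_x)$ has the same effect on phases as twisting by $L$.

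Call a semistable object $E$ of phase $\phi$ \emph{bad} if $\phi^-(E \otimes L^{-1}) < \phi - 1/2$ or $\phi^+(E \otimes L) > \phi + 1/2$. It suffices to show that there are no bad objects. If there are, their masses have a positive infimum, and we choose a bad $E$ whose mass is less than twice this infimum.

Suppose the last HN factor $F$ of $E(-D_x)$ has phase $\psi < \phi - 1/2$. Take cohomology with respect to the heart $\cB = \cP([\psi - 1/2, \psi + 1/2))$. Since $\rH^0_{\cB}(E) = 0$, there are surjections
\begin{equation*}
\rH^0_{\cB}(T[-1]) \twoheadrightarrow \rH^0_{\cB}(E(-D_x)) \twoheadrightarrow F.
\end{equation*}
The function $\Re(e^{-i\pi\psi} Z)$ is additive and nonnegative on $\cB$, so $m(F) \leq m(T) \leq m(E)/2$. Thus $F$ is not bad, and $\phi^+(F(D_x)) \leq \psi + 1/2 < \phi$. This contradicts $\Hom(E, F(D_x)) \neq 0$.

Suppose instead that the first HN factor $F$ of $E(D_y)$ has phase $\psi > \phi + 1/2$. Then $F$ is a subobject of $\rH^0_{\cB}(T')$, so again $F$ is not bad. This contradicts $\Hom(F(-D_y), E) \neq 0$.
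\end{proof}

\subsection{Uniqueness}

\begin{lemma}
\label{lemma-flag}
Let $X$ be a smooth projective scheme with a very ample line bundle $L$. Let $\sigma$ and $\nu$ be good stability conditions on $X$ which satisfy~\eqref{equation-twist} and have the same central charge. If each skyscraper sheaf is semistable of the same phase for $\sigma$ and for $\nu$, then $\sigma = \nu$.
\end{lemma}

\begin{proof}
We may assume $X$ is connected. We use induction on $\dim X$, the case of a point being clear. Let $D \in |L|$ be smooth. By~\eqref{equation-twist} and fact~\ref{fact-pullback}, both stability conditions restrict to $D$. The restrictions satisfy the hypotheses of the lemma, so they agree. Hence for every $E$, the object $E_D = E \otimes \cO_D$ has the same HN filtration for $\sigma$ and $\nu$.

Let $E \in \cP_\sigma(\phi)$ be nonzero, and set $\psi = \phi_\nu^+(E)$. We claim that $\psi < \phi + 1$. Choose a $\nu$-stable subobject $F$ of the first $\nu$-HN factor of $E$. The cone $Q$ of $F \to E$ lies in $\cP_\nu(\leq \psi)$. Choose $D$ through a point of the support of $F$, so that the cone $F_D$ of $s \colon F \otimes L^{-1} \to F$ is nonzero. It lies in $\cP_\nu(\geq \psi)$ by~\eqref{equation-twist}.

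We have $\phi^+_\nu(F_D) > \psi$. If $s = 0$, this holds because $F \otimes L^{-1}[1]$ is a summand of $F_D$. If $s \neq 0$, then $F_D$ has no nonzero map to a $\nu$-stable object $S$ of phase $\psi$. Indeed, $\Hom(F \otimes L^{-1}[1], S) = 0$, so such a map would restrict to an isomorphism $F \to S$ which kills $s$.

Since $Q_D[-1] \in \cP_\nu(\leq \psi)$, the triangle $Q_D[-1] \to F_D \to E_D$ now gives
\begin{equation*}
\psi < \phi_\nu^+(E_D) = \phi_\sigma^+(E_D) \leq \phi + 1,
\end{equation*}
as claimed. The claim also holds with $\sigma$ and $\nu$ exchanged. Applying this to the last $\nu$-HN factor of $E$ gives $\phi_\nu^-(E) > \phi - 1$. Thus $\cP_\sigma(\phi) \subset \cP_\nu((\phi-1, \phi+1))$, and vice versa.

We conclude as in \cite[Lemma 6.4]{bridgeland}. Take the triangle $E' \to E \to E''$ with $E' \in \cP_\nu((\phi, \phi+1))$ and $E'' \in \cP_\nu((\phi-1, \phi])$. Then $E' \in \cP_\sigma(> \phi - 1)$ and $E''[-1] \in \cP_\sigma(< \phi)$, so $E' \in \cP_\sigma((\phi-1, \phi])$. Comparing central charges gives $E' = 0$. Then $E = E''$ has central charge in $\bR_{>0} e^{i\pi\phi}$, so $E \in \cP_\nu(\phi)$.
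\end{proof}

\begin{proposition}
\label{proposition-unique}
Two good stability conditions on $A$ with the same central charge differ by an even shift.
\end{proposition}

\begin{proof}
By fact~\ref{fact-connected}, after an even shift they give the same phase to skyscraper sheaves. By Lemmas~\ref{lemma-twist} and~\ref{lemma-flag}, they then have the same image under the bijection $[k]^\sharp$ for $k \gg 0$.
\end{proof}

\subsection{Existence}
Let $\bH_A \subset \NS(A)_{\bC}$ be the set of classes $z = B + i\omega$ with $\omega$ ample. For $z \in \bH_A$, set $Z_z = \int_A e^{-z} \ch(-)$.

\begin{proposition}
\label{proposition-standard}
For each $z \in \bH_A$ there is a unique good stability condition $\sigma_z$ on $A$ with central charge $Z_z$ for which skyscraper sheaves have phase $0$. The stability conditions $\sigma_z$, $\sigma_z$, and $\sigma_{(z,z)}$ on $A$, $A$, and $A \times A$ satisfy~\eqref{equation-multiplicative}.
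\end{proposition}

\begin{proof}
Uniqueness is Proposition~\ref{proposition-unique}. Together with fact~\ref{fact-deformation}, it shows that the set $\mathcal{U}$ of $z$ for which $\sigma_z$ exists is open, and that $\sigma_z$ depends continuously on $z \in \mathcal{U}$.

First let $z = iH$, where $H$ is the hyperplane class of an embedding $A \subset \bP^r$. By Grothendieck--Riemann--Roch, the central charge of $\sigma_a^A$ is $\int e^{-iaH} T(H) \ch(-)$, where $T$ is a polynomial with constant term $1$. For $k \gg 0$, define $\rho_k$ by $[k]^\sharp \rho_k = \sigma^A_{k^2}$. Since $[k]^*H = k^2 H$, its central charge is
\begin{equation*}
W_k = \textstyle\int e^{-iH} T_k \, \ch(-), \quad \text{where } T_k = T(H/k^2).
\end{equation*}
Theorem~\ref{theorem-projective}\eqref{projective-support} says that $|\int H^p T_k \ch(E)| \leq C |W_k(E)|$ for all $p$ and all $\rho_k$-semistable $E$, with $C$ independent of $k$. The coefficients of the polynomial $T_k^{-1} - 1$ in $H$ are $O(k^{-2})$. Hence $|Z_{iH} - W_k| \leq C' k^{-2} |W_k|$ on $\rho_k$-semistable objects. By fact~\ref{fact-deformation} and uniqueness, $\sigma_{iH}$ exists, and the slicings of $\rho_k$ converge to its slicing.

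The same argument applies to $A \times A \subset \bP^r \times \bP^r$. The $\rho_k$ satisfy~\eqref{equation-multiplicative} by Theorem~\ref{theorem-products}, and~\eqref{equation-multiplicative} passes to limits of slicings. This proves the proposition for $z = iH$.

Tensoring by a line bundle translates $z$ by its class, and $f^\sharp \sigma_z = \sigma_{f^*z}$ for an isogeny $f$. These operations and their inverses preserve both existence and~\eqref{equation-multiplicative}. So the proposition holds whenever $B$ and $\omega$ are rational. Moreover, $\mathcal{U}$ is invariant under $\NS(A)_{\bQ} \rtimes \End(A)_{\bQ}^\times$. This group is dense in $\NS(A)_{\bR} \rtimes \End(A)_{\bR}^\times$, which acts transitively on $\bH_A$ because a positive Rosati-symmetric endomorphism has a symmetric square root. As $\mathcal{U}$ is open and nonempty, $\mathcal{U} = \bH_A$. The same holds for $A \times A$, and~\eqref{equation-multiplicative} follows for all $z$ by continuity.
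\end{proof}

\section{Tensor factors}
\label{section-factors}

In this section we prove Theorem~\ref{theorem-factors}. We give a general criterion for a stability condition to pass to a tensor factor, and then verify it for abelian varieties.

\subsection{The partial swap}
Let $\cC$ and $\cD$ be nonzero smooth proper categories, and set $\cT = \cC \otimes \cD$. We number the factors of
\begin{equation*}
\cT \otimes \cT = \cC \otimes \cD \otimes \cC \otimes \cD
\end{equation*}
from $1$ to $4$, and use subscripts to indicate the factors in which an object is placed. Let $\tau$ be the autoequivalence exchanging the factors $1$ and $3$. By \emph{contracting} a factor we mean applying $\RHom(G,-)$ to it, where $G$ is a generator of that factor.

The homotopy category of a proper category is Krull--Schmidt. We need the following consequence of this.

\begin{lemma}
\label{lemma-summand}
Let $F \in \cD$ be indecomposable.
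\begin{enumerate}
\item \label{summand-object} If $E \in \cC$ is indecomposable, then so is $E \boxtimes F$.
\item \label{summand-arrow} If $u$ is a morphism in the homotopy category of $\cC$, then every direct summand of the arrow $u \boxtimes \id_F$ is isomorphic to $u' \boxtimes \id_F$ for a direct summand $u'$ of $u$.
\item \label{summand-cancel} If $E \boxtimes F \simeq E' \boxtimes F$, then $E \simeq E'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The algebra $\End(F)$ is local, and $F \not\simeq F[j]$ for $j \neq 0$. So the finite-dimensional graded algebra $\Ext^*(F,F)$ has an augmentation to $\bC$ with nilpotent kernel. By the K\"unneth formula, the augmentation defines a functor $r$ from the full subcategory of objects $E \boxtimes F$ to the homotopy category of $\cC$. It is left inverse to $- \boxtimes F$, and its kernel is a nilpotent ideal. This gives~\eqref{summand-cancel}. Idempotents which agree modulo a nilpotent ideal are conjugate. So an idempotent endomorphism $e$ of $E \boxtimes F$, or of the arrow $u \boxtimes \id_F$, is conjugate to $r(e) \boxtimes \id_F$. This gives~\eqref{summand-object} and~\eqref{summand-arrow}.
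\end{proof}

\begin{proposition}
\label{proposition-factor}
Let $\sigma = (Z, \cP)$ be a good stability condition on $\cT$. Assume there is a $\tau$-invariant slicing $\mathcal{Q}$ on $\cT \otimes \cT$ such that $\cP(\phi) \boxtimes \cP(\psi) \subset \mathcal{Q}(\phi + \psi)$ for all $\phi$ and $\psi$. Then there is an object $F \in \cD$ such that
\begin{equation*}
Z_{\cC}(E) = Z(E \boxtimes F), \qquad \cP_{\cC}(\phi) = \{ E \in \cC \mid E \boxtimes F \in \cP(\phi) \}
\end{equation*}
is a good stability condition on $\cC$. It is fixed by every autoequivalence $\gamma$ of $\cC$ such that $\gamma \otimes \id$ fixes $\sigma$.
\end{proposition}

\begin{proof}
If $K \to M$ and $K' \to M'$ are the first HN factors of two nonzero objects of $\cT$, then by hypothesis $K \boxtimes K' \to M \boxtimes M'$ is the first HN factor with respect to $\mathcal{Q}$.

We begin by finding a semistable external product. Let $M$ be any nonzero external product of objects of $\cC$ and $\cD$, and let $K$ be its first HN factor. Since $\tau$ fixes $M \boxtimes M$ and $\mathcal{Q}$, it fixes $K \boxtimes K$. In other words,
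\begin{equation*}
K_{12} \boxtimes K_{34} \simeq K_{14} \boxtimes K_{32}.
\end{equation*}
Contract the factors $3$ and $4$. The left side becomes a nonzero direct sum of shifts of $K$, and the right side becomes an external product. Decompose both factors of this product into indecomposables. By Lemma~\ref{lemma-summand}\eqref{summand-object} and the Krull--Schmidt property, $K$ has a summand $M_0 = E_0 \boxtimes F$ with $E_0$ and $F$ indecomposable. In particular, $M_0$ is semistable.

Now let $E \in \cC$ be nonzero, and let $f \colon K \to E \boxtimes F$ be the first HN factor. We have
\begin{equation*}
\tau((E \boxtimes F) \boxtimes M_0) \simeq M_0 \boxtimes (E \boxtimes F).
\end{equation*}
Both $\tau(f \boxtimes \id_{M_0})$ and $\id_{M_0} \boxtimes f$ give the first HN factor of this object. So there is an isomorphism of arrows
\begin{equation*}
(\id_{E_0})_1 \boxtimes f_{32} \boxtimes (\id_F)_4 \simeq (\id_{E_0})_1 \boxtimes (\id_F)_2 \boxtimes f_{34}.
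\end{equation*}
Contract the factors $1$ and $4$. The left side becomes a nonzero direct sum of shifts of $f$, and the right side becomes $u \boxtimes \id_F$ for a morphism $u$ in $\cC$. By Lemma~\ref{lemma-summand}, the arrow $f$ is isomorphic to $u' \boxtimes \id_F$ for some $u' \colon E' \to E$. Replacing $E$ by the cone of $u'$ and using induction on the number of HN factors, we obtain an HN filtration of $E$ with respect to $\cP_{\cC}$.

The functor $- \boxtimes F$ is faithful, which gives the vanishing of morphisms required of a slicing. It has adjoints, so $Z_{\cC}$ is numerical. Finally, $h(E) h(F) = h(E \boxtimes F)$ when $h$ is computed with the external product of the generators, so the mass-Hom bound is inherited from $\sigma$. The last assertion is immediate from the formulas.
\end{proof}

\subsection{Clifford operators}
\label{section-clifford}
Let $\cC$ be a connected smooth proper category. By \cite{toen-vaquie}, its autoequivalences form a $\bG_m$-gerbe over a locally algebraic group with Lie algebra $\HH^1(\cC)$. We denote the identity component of this group by $\Aut^0(\cC)$.

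Assume $\cC \subset \Db(X)$ is geometric. Let $\rH(\cC) \subset \rH^*(X, \bQ)$ be the image of the cohomological transform of the projection functor. It is functorial in $\cC$. Its complexification is $\bigoplus_j \HH_j(\cC)$, where $\HH_j(\cC)$ is the part lying in $\bigoplus_{p-q=j} \rH^{p,q}(X)$; see \cite{kuznetsov-HH, perry-IHC}. In particular, complex conjugation exchanges $\HH_j(\cC)$ and $\HH_{-j}(\cC)$.

Assume also that $\Aut^0(\cC)$ is an abelian variety, and set $V = \rH_1(\Aut^0(\cC), \bQ)$. The gerbe is killed by an isogeny $G' \to \Aut^0(\cC)$, so there is a family of kernels on $X \times X \times G'$. The K\"unneth component of its Mukai vector along $\rH^1(G')$ defines a map
\begin{equation*}
c \colon V \to \End(\rH(\cC))
\end{equation*}
with values in odd operators. By construction, $c$ is equivariant for the conjugation action of autoequivalences of $\cC$.

Now let $\cT = \Db(A, \alpha)$, which is geometric because it is a component of the derived category of a Severi--Brauer variety. Choose an isogeny $\pi \colon A \to A$ and a trivialization of $\pi^*\alpha$. The functor $\pi^* \colon \cT \to \Db(A)$ exhibits $\cT$ as the invariant category for a finite group acting through translations and $\Pic^0(A)$. It induces an isomorphism $\rH(\cT) \cong \rH^*(A, \bQ)$. The group $\Aut^0(\cT)$ is an extension of $A$ by $\hat{A}$, and after an isogeny its action lifts along $\pi^*$ to the action of $A \times \hat{A}$ on $\Db(A)$. So $c$ is the same as in the untwisted case \cite{GLO}. Namely, with $U = \rH_1(A, \bQ)$ we have
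\begin{equation*}
V = U \oplus U^\vee, \qquad \rH(\cT) = \textstyle\bigwedge^* U^\vee, \qquad c(u, \lambda) = \iota_u + \lambda \wedge.
\end{equation*}
Here $\iota_u$ is contraction. The formula $c(v)c(w) + c(w)c(v) = q(v,w)$ defines a nondegenerate symmetric form $q$ on $V$, which is invariant under the complex structure $I$ of $V_{\bR}$.

For $z \in \bH_A$, regard $Z_z = \int e^{-z} \wedge (-)$ as a functional on $\rH(\cT)_{\bC}$. It is annihilated by the maximal isotropic subspace
\begin{equation*}
N_z = \{ (u, -\iota_u z) \mid u \in U_{\bC} \} \subset V_{\bC},
\end{equation*}
and this property determines it up to a scalar. By fact~\ref{fact-descent}, $\sigma_z$ induces a good stability condition on $\cT$, which we again denote by $\sigma_z$.

\begin{lemma}
\label{lemma-invariant}
Let $\Phi$ be an autoequivalence of $\cT$ of finite order. If the action of $\Phi$ on $V_{\bC}$ preserves $N_z$, then $\Phi$ fixes $\sigma_z$.
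\end{lemma}

\begin{proof}
The central charge of $\Phi \cdot \sigma_z$ is a multiple of $Z_z$. The group $\Aut^0(\cT)$ fixes $\sigma_z$ and is normalized by $\Phi$, so it fixes $\Phi \cdot \sigma_z$ as well. By fact~\ref{fact-descent}, the latter is therefore induced from a good stability condition on $A$. Proposition~\ref{proposition-unique} shows that $\Phi \cdot \sigma_z = \sigma_z \cdot \mu$ for some $\mu \in \bC$, where $\bC$ acts on stability conditions in the usual way. This action is free and commutes with $\Phi$. As $\Phi$ has finite order, $\mu = 0$.
\end{proof}

\begin{lemma}
\label{lemma-linear-algebra}
Let $\theta$ be a polarization of the Hodge structure $V$. Then there is a $z \in \bH_A$ such that $N_z$ is an eigenspace of a real polynomial in the endomorphism $\psi$ of $V$ defined by $q(v,w) = \theta(\psi v, w)$.
\end{lemma}

\begin{proof}
The endomorphism $\psi$ is rational and invertible, and commutes with $I$. Choose the sign of $\theta$ so that $g(v,w) = \theta(Iv,w)$ is positive definite. Then $q(v,w) = g(Sv,w)$ with $S = -I\psi$. So $S$ is $g$-symmetric, and $S^2 = -\psi^2$ is positive. Set
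\begin{equation*}
J = \psi \, (-\psi^2)^{-1/2} = I \cdot \mathrm{sign}(S).
\end{equation*}
This is a real polynomial in $\psi$, so it lies in $\End(A \times \hat{A})_{\bR}$. It preserves $q$ and satisfies $J^2 = -1$, and the form $q(IJv, v)$ is definite.

The $i$-eigenspace $N \subset V_{\bC}$ of $J$ is maximal isotropic and $I$-invariant. We claim that $N \cap U^\vee_{\bC} = 0$. Otherwise this intersection contains an eigenvector of $I$. Its real and imaginary parts $v$ lie in the isotropic subspace $U^\vee_{\bR}$ and satisfy $IJv = \pm v$, so they vanish by definiteness, a contradiction.

Hence $N = N_z$ for a complex $2$-form $z = B + i\omega$ on $U$, which has type $(1,1)$ since $N$ is $I$-invariant. After conjugating by the isometry $(u, \lambda) \mapsto (u, \lambda + \iota_u B)$, the operator $J$ becomes
\begin{equation*}
(u, \lambda) \mapsto (-\omega^{-1}\lambda, \iota_u \omega).
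\end{equation*}
So $\omega(u, Iu)$ is definite. The blocks $U^\vee \to U$ and $U \to U$ of $J$ are $-\omega^{-1}$ and $-\omega^{-1}B$. These are real linear combinations of homomorphisms of abelian varieties, so $B, \omega \in \NS(A)_{\bR}$. Thus $z$ or $\bar{z}$ lies in $\bH_A$, and both $N_z$ and $N_{\bar{z}}$ are eigenspaces of $J$.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem-factors}}
Set $\cT = \cC \otimes \cD \simeq \Db(A, \alpha)$, and let a finite group $\Gamma$ act on $\cC$, and hence on $\cT$. By the K\"unneth formula, $\cC$ and $\cD$ are connected and $\HH^1(\cT) = \HH^1(\cC) \oplus \HH^1(\cD)$. So the homomorphism
\begin{equation*}
\Aut^0(\cC) \times \Aut^0(\cD) \to \Aut^0(\cT)
\end{equation*}
is an isogeny, and gives a $\Gamma$-invariant decomposition of Hodge structures $V = V_{\cC} \oplus V_{\cD}$. The two families of autoequivalences commute, so the corresponding operators $c(v)$ anticommute. This means that the decomposition is orthogonal for $q$.

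Choose a $\Gamma$-invariant polarization on each summand, let $\theta$ be their sum, and let $z$ be given by Lemma~\ref{lemma-linear-algebra}. The endomorphism $\psi$ commutes with $\Gamma$ and preserves the two summands. Hence $N_z$ is $\Gamma$-invariant, and
\begin{equation}
\label{equation-split}
N_z = (N_z \cap V_{\cC, \bC}) \oplus (N_z \cap V_{\cD, \bC}).
\end{equation}
By Lemma~\ref{lemma-invariant}, $\sigma_z$ is $\Gamma$-invariant.

The category $\cT \otimes \cT$ is a twisted derived category of $A \times A$, and $N_{(z,z)} = N_z \oplus N_z$. The involution $\tau$ acts on $V \oplus V$ by exchanging the two copies of $V_{\cC}$, so it preserves $N_{(z,z)}$ by~\eqref{equation-split}. By Lemma~\ref{lemma-invariant}, it fixes $\sigma_{(z,z)}$. By Proposition~\ref{proposition-standard}, the slicing of $\sigma_{(z,z)}$ therefore satisfies the hypothesis of Proposition~\ref{proposition-factor} for $\sigma = \sigma_z$. That proposition gives a good $\Gamma$-invariant stability condition on $\cC$. \qed

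\section{Noncommutative abelian varieties}
\label{section-nc}

It remains to show that Theorem~\ref{theorem-factors} applies to noncommutative abelian varieties. Throughout this section, $\cC \subset \Db(X)$ is a connected geometric Calabi--Yau category of dimension $n$, and $G = \Aut^0(\cC)$.

\subsection{The group of autoequivalences}
The Calabi--Yau structure makes $\HH_*(\cC)$ a free $\HH^*(\cC)$-module on a generator $\Omega \in \HH_n(\cC)$. In particular, $\HH_j(\cC) = 0$ for $|j| > n$. The category $\Fun(\cC, \cC) \simeq \cC \otimes \cC^{\mathrm{op}}$ is connected and Calabi--Yau of dimension $2n$. Serre duality for the identity functor shows that the products
\begin{equation}
\label{equation-perfect}
\HH^j(\cC) \otimes \HH^{2n-j}(\cC) \to \HH^{2n}(\cC) \cong \bC
\end{equation}
are perfect pairings.

We also use the following description of the module structure. Let $\mathcal{K}$ be a kernel on $X \times X \times S$, with $S$ smooth and projective, whose fiber at $s \in S$ is the projection kernel of $\cC$. Let $\partial$ be a tangent vector at $s$, with Kodaira--Spencer class $\kappa \in \HH^1(\cC)$. The contraction of the Atiyah class of $\mathcal{K}$ with $\partial$ is $\kappa$, so the contraction of $\ch(\mathcal{K})$ with $\partial$ is the image of $\kappa$ under the semiregularity map \cite{BF}. Cohomological transforms agree with the functoriality of Hochschild homology \cite{CW, ramadoss}. Hence, up to sign, $\kappa$ acts on $\HH_*(\cC)$ by the $\rH^0(\Omega^1_S)$-component of the Mukai vector of $\mathcal{K}$, evaluated on $\partial$.

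\begin{lemma}
\label{lemma-abelian}
The group $G$ is an abelian variety.
\end{lemma}

\begin{proof}
Otherwise, by Chevalley's theorem $G$ has a subgroup isomorphic to $\bG_a$ or $\bG_m$. The gerbe is trivial on this curve, so there is a family of kernels over it, and we extend the family to $S = \bP^1$. As $\bP^1$ has no holomorphic $1$-forms, a nonzero tangent vector $\kappa \in \HH^1(\cC)$ to the subgroup acts by zero on $\HH_*(\cC)$. This contradicts $\kappa \cdot \Omega \neq 0$.
\end{proof}

So the operators $c(v)$ of \S\ref{section-clifford} are defined. We have $V_{\bC} = \HH^1(\cC) \oplus \overline{\HH^1(\cC)}$. For $a \in \HH^1(\cC)$, the operator $c(a)$ is the action of $a$ up to sign, and lowers the Hochschild degree by $1$. Its complex conjugate $c(\bar{a})$ raises the degree by $1$.

Let $K_g$, $g \in G'$, be the family of autoequivalences over an isogenous cover $G'$ of $G$. Since $G$ is commutative, there is a line bundle $M$ on $G' \times G'$ and an isomorphism of families
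\begin{equation}
\label{equation-commutator}
K_g \circ K_{g'} \simeq (K_{g'} \circ K_g) \otimes M_{(g,g')}.
\end{equation}
Taking K\"unneth components along $\rH^1(G') \otimes \rH^1(G')$ gives
\begin{equation*}
c(v)c(w) + c(w)c(v) = q(v,w),
\end{equation*}
where $q$ is, up to sign, the corresponding component of $c_1(M)$. In particular, $\HH^1(\cC)$ and its conjugate are isotropic for $q$.

\begin{lemma}
\label{lemma-nondegenerate}
The form $q$ is nondegenerate, and $\dim \HH^1(\cC) \leq 2n$. If equality holds, then $\HH^*(\cC)$ is the exterior algebra on $\HH^1(\cC)$.
\end{lemma}

\begin{proof}
Suppose $a \in \HH^1(\cC)$ satisfies $q(a, \bar{b}) = 0$ for all $b \in \HH^1(\cC)$. We have $c(\bar{b})\Omega = 0$ for degree reasons, so $y = c(a)\Omega$ is killed by every $c(\bar{b})$. Then $\bar{y} \in \HH_{1-n}(\cC) = \HH^{2n-1}(\cC) \cdot \Omega$ is killed by all of $\HH^1(\cC)$. By~\eqref{equation-perfect} we get $y = 0$, and hence $a = 0$. Thus $q$ is nondegenerate.

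As a module over the Clifford algebra of $q$, we therefore have
\begin{equation*}
\HH_*(\cC) \cong \textstyle\bigwedge^* \HH^1(\cC) \otimes Y,
\end{equation*}
where $Y$ is the graded subspace killed by all $c(\bar{b})$. It contains $\Omega$. Since $\HH_*(\cC)$ lies in degrees $[-n,n]$, we get $\dim \HH^1(\cC) \leq 2n$. If equality holds, then $Y$ must lie in degree $n$, so $Y = \bC \Omega$.
\end{proof}

\begin{proposition}
\label{proposition-endofunctors}
If $\dim \HH^1(\cC) = 2n$, then $\cC \otimes \cC^{\mathrm{op}} \simeq \Db(G, \alpha)$ for a Brauer class $\alpha$ on $G$.
\end{proposition}

\begin{proof}
The universal twisted family of autoequivalences defines a functor
\begin{equation*}
\Psi \colon \Db(G, \alpha) \to \Fun(\cC, \cC), \qquad \cO_g \mapsto K_g.
\end{equation*}
The algebra map $\Ext^*(\cO_g, \cO_g) \to \Ext^*(K_g, K_g) \cong \HH^*(\cC)$ is an isomorphism in degree $1$, and hence in all degrees by Lemma~\ref{lemma-nondegenerate}. So $\Psi$ is fully faithful on objects supported at any one point.

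We claim that $\RHom(K_g, \id) = 0$ for $g \neq 0$. Suppose this complex is nonzero, and lift $g$ to $G'$. By~\eqref{equation-commutator}, conjugating by the family $K_{g'}$ shows that $\RHom(K_g, \id) \otimes \cO_{G'}$ is unchanged by tensoring with $M|_{\{g\} \times G'}$. So this line bundle is trivial. Since $q$ is nondegenerate, $g$ lies in a fixed finite subgroup of $G$.

Let $R$ be the image of $\id$ under the right adjoint of $\Psi$. We have just seen that $R$ has finite support. Let $R_g \neq 0$ be its summand supported at $g$, and let $Q$ be the cone of the counit $\Psi(R_g) \to \id$. Full faithfulness at $g$ gives $\RHom(K_g, Q) = 0$. By the Calabi--Yau property, $\RHom(Q, K_g) = 0$ as well. So the triangle splits, and $\Psi(R_g) \simeq \id$ because $\id$ is indecomposable. Then $R_g$ is simple and has no negative self-extensions, so $R_g \simeq \cO_g[j]$ for some $j$. As $K_g$ has finite order, $j = 0$ and $g = 0$. This proves the claim.

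By the claim, $\RHom(K_g, K_{g'}) = 0$ whenever $g \neq g'$. Skyscraper sheaves form a spanning class, so $\Psi$ is fully faithful by \cite[Theorem 2.3]{bridgeland-FM}. Its image is a nonzero admissible subcategory of a connected Calabi--Yau category. Such a subcategory is an orthogonal summand, so it is the whole category.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem-main} and Corollary~\ref{corollary-quotients}}
Part~\eqref{main-inequality} of the theorem is contained in Lemma~\ref{lemma-nondegenerate}. Part~\eqref{main-stability} follows from Proposition~\ref{proposition-endofunctors} and Theorem~\ref{theorem-factors}, applied with $\cD = \cC^{\mathrm{op}}$.

For the corollary, the category $\cC^\Gamma$ is smooth and proper, and fact~\ref{fact-descent} gives a good stability condition on it. By \cite[Theorem 2.35]{HLR}, for a stability condition with a mass-Hom bound on a smooth proper category over $\bC$, the semistable objects of fixed class and phase form an algebraic stack of finite type with a proper good moduli space. \qed

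\end{document}
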